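\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hc}{\hat c}

\title{Single-Digit Integrality Gaps for Asymmetric TSP Paths and Tours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Asymmetric Traveling Salesperson Path Problem (ATSPP) asks for a cheapest route from $s$ to $t$ through every point of a directed metric. If the route must return to its start, we get the Asymmetric TSP (ATSP). For both problems, the best known bound on the integrality gap of the subtour elimination LP is about $12.26$, due to Hajiaghayi and Yun.

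\medskip
We lower this bound to $64/7<9.15$ for ATSPP and to $6$ for ATSP, with deterministic polynomial-time algorithms. We reroute the LP solution until the vertices can be ordered so that each one receives a unit of flow from earlier vertices or sends a unit to them. One minimum-cost flow computation then yields a connected integral solution.

\medskip
For node-weighted instances, which include unweighted digraphs, the same method gives a bound of $4$ for both problems.
\end{abstract}

\section{Introduction}

An instance of the Asymmetric Traveling Salesperson Path Problem (ATSPP) consists of $n$ vertices, two terminals $s$ and $t$, and nonnegative distances that obey the triangle inequality but may depend on the direction of travel. We want a cheapest Hamiltonian path from $s$ to $t$. Asking for a Hamiltonian cycle instead gives the Asymmetric TSP (ATSP). The standard relaxation of either problem is the subtour elimination LP. Its \emph{integrality gap} is the worst-case ratio between the cost of an optimal solution and the LP value.

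Friggstad, Gupta and Singh~\cite{FGS} bounded the gap for ATSPP by $O(\log n/\log\log n)$, matching the bound of Asadpour et al.~\cite{AGMSS} for ATSP. Svensson, Tarnawski and V\'egh~\cite{STV20} later proved that the gap for ATSP is constant. K\"ohne, Traub and Vygen~\cite{KTV} showed that a gap of $\rho$ for ATSP implies a gap of at most $4\rho-3$ for ATSPP. Traub and Vygen brought the constant for ATSP down to $22$~\cite{TV22}, and then to $17$ for both problems~\cite{TV25}. Vygen~\cite{Vygen} obtained less than $14.7$ for ATSP and $15$ for ATSPP. The current record for both is $6+\sqrt2+\sqrt{15+6\sqrt2}\approx12.26$, by Hajiaghayi and Yun~\cite{HY}. We prove the following.

\begin{theorem}\label{thm:path}
The subtour elimination LP for ATSPP has integrality gap at most $64/7<9.15$.
\end{theorem}

\begin{theorem}\label{thm:tour}
The subtour elimination LP for ATSP has integrality gap at most $6$.
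\end{theorem}

Both proofs give deterministic polynomial-time algorithms with these guarantees relative to the LP. Li~\cite{Li} showed that, for constants $\alpha>1$ and $\varepsilon>0$, an $\alpha$-approximation for ATSP yields an $(\alpha+\varepsilon)$-approximation for ATSPP. So Theorem~\ref{thm:tour} also gives a $(6+\varepsilon)$-approximation for ATSPP, although that guarantee is not relative to the LP.

In Section~\ref{sec:node} we prove a bound of $4$ for node-weighted instances of both problems. For unweighted digraphs, the previous bounds on the gap were $3+2\sqrt2\approx5.83$ for tours~\cite{Vygen} and $5+2\sqrt2\approx7.83$ for paths~\cite{CT}.

We do not determine the gaps exactly. The best lower bound remains $2$~\cite{CGK,FGS}.

\subsection{Our Approach}

The constants above all rest on Svensson's algorithm~\cite{Sve15}, which merges components by repeatedly computing subtour covers. We replace it by a single rounding step. Suppose the vertices can be ordered so that each one, except the first, receives a unit of flow from earlier vertices or sends a unit to them. These conditions are lower bounds in a network flow problem. Hence there is an integral flow of no greater cost that satisfies them, and this flow is connected. The task is therefore to create such an order cheaply.

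Consider first a node-weighted instance. Among the vertices not yet ordered, take a strong component $S$ that is entered only from ordered vertices. The LP sends at least one unit of flow into $S$. We divert this unit to the start of a path $P$ whose weight is at least the diameter of $S$, send it along $P$, and return it to where it entered $S$. The vertices of $P$ can now be appended to the order, at a cost of three times their weight. The returned flow starts at an ordered vertex, so it can be used again for the rest of $S$.

In general, LP duality puts the weights on a laminar family of tight cuts. A path can be charged to the cuts it crosses, but later paths must then avoid those cuts. So we order each such set from the inside out, without help from the flow that enters it. To afford this we double the LP solution. The doubled flow splits into a part heading inwards and a part heading outwards, and every subset carries a full unit of one of them. Making the two parts cooperate needs further detours. These can be placed in two mirror-image ways that charge different sets, which halves their cost. The total is $2+3+1=6$.

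For paths, the total weight of the cuts can be twice the LP value, and the second copy of the LP solution must be brought back to its start. We offset part of this loss by taking the best of three initial walks.

Several ingredients come from earlier work. Sending a unit of flow through an auxiliary vertex before rounding is due to Svensson~\cite{Sve15}. The laminar weights are from~\cite{STV20}. Strongly connected laminar sets, nice paths, and charging to a heaviest nice path are from~\cite{TV22}. Doubling the flow and splitting it in two is modeled on the split graph of~\cite{STV18,STV20}. The two paths of Lemma~\ref{lem:two}, and the way we concatenate them, are from~\cite{KTV}. Initial walks built from these paths or from a heaviest nice path are used in~\cite{TV25,HY}. The new parts are the ordering criterion and the construction in Section~\ref{sec:connect} that meets it.

\subsection{Other Related Work}

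Before~\cite{FGS}, the gap for ATSPP was bounded by $O(\sqrt n)$~\cite{NR} and by $O(\log n)$~\cite{FSS}. Feige and Singh~\cite{FS} gave the first reduction from ATSPP to ATSP, losing a factor of $2+\varepsilon$ in the approximation ratio. It was also shown in~\cite{FGS} that the strong thin tree conjecture implies a constant gap for ATSPP. A recent preprint~\cite{OAI} proves that conjecture with an unspecified constant. We do not use thin trees.

\subsection{Notation and Preliminaries}

Every ordered pair $uv$ of vertices of $V$ is an arc, with cost $c_{uv}\ge0$. Loops cost $0$. We allow $s=t$, which stands for ATSP. Let $\partial(U;U')$ be the set of arcs from $U$ to $U'$, and put $\partial^+(U)=\partial(U;V\setminus U)$ and $\partial^-(U)=\partial(V\setminus U;U)$. We omit braces around single vertices.

Vectors on arcs are nonnegative. For such a vector $z$ we write $z(F)=\sum_{a\in F}z_a$ and $c(z)=\sum_a c_az_a$. We let $z^U$ be the restriction of $z$ to arcs with both ends in $U$. A walk is identified with its vector of arc multiplicities. Two vectors are \emph{equivalent} if they have the same net outflow at every vertex. A \emph{unit $s$-$t$ flow} is a vector equivalent to the single arc $st$; for $s=t$ it is a circulation. If an integral unit $s$-$t$ flow has weakly connected support spanning $V$, then shortcutting an Euler walk gives a Hamiltonian path (or cycle) of no greater cost.

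For distributions $\mu,\nu$ on $V$, put $c(\mu,\nu)=\sum_{u,v}\mu(u)\nu(v)c_{uv}$. A vertex may stand for the point mass on it.

\section{The Rounding Algorithm}\label{sec:round}

We use the following form of the subtour elimination LP.
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad & c(x)\\
\text{subject to}\quad & x \text{ is a unit $s$-$t$ flow},\\
& x(\partial^-(U))\ge1 \qquad \text{for all } \emptyset\ne U\subseteq V\setminus\{s,t\}.
\end{aligned}
\end{equation}
The version in~\cite{FGS} also has degree constraints. Its feasible solutions are feasible for~\eqref{eq:lp}, so our bounds apply to it too. Compute an optimal solution $x$ by the ellipsoid method. Let $\LP=c(x)$, and let $G=(V,E)$ be the support of $x$.

\begin{definition}
Given a vector $z$ and a set $X\subseteq V$, repeatedly add to $X$ a vertex $v\notin X$ with $z(\partial(X;v))\ge1$ or $z(\partial(v;X))\ge1$. The original set \emph{spans} $U$ in $z$ if the final set contains $U$.
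\end{definition}

The final set does not depend on the order of the additions, and it can only grow when $X$ or $z$ grows. In particular, spanning is transitive.

\begin{lemma}\label{lem:round}
Let $z$ be a unit $s$-$t$ flow, let $U_1,\dots,U_k$ partition $V$, and suppose that $R_i\subseteq U_i$ spans $U_i$ in $z^{U_i}$ for each $i$. In polynomial time one can find an integral unit $s$-$t$ flow $\bar z$ within the support of $z$ such that $c(\bar z)\le c(z)$ and every vertex of $U_i$ is weakly connected in $\bar z$ to a vertex of $R_i$.
\end{lemma}

\begin{proof}
Order each $U_i$ by listing $R_i$ first and then the other vertices as they are added. We modify the support of $z$ into a network. Let $v\in U_i\setminus R_i$. If $v$ receives at least one unit from earlier vertices of $U_i$, create a node $v'$, redirect the arcs from these vertices to end at $v'$, and add an arc $v'v$ with cost $0$ and lower bound $1$. Otherwise $v$ sends at least one unit to earlier vertices of $U_i$, and we do the same with all directions reversed.

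An arc is redirected only on behalf of its later end, hence at most once. So $z$ gives a feasible flow of cost $c(z)$ in the network. Take an integral minimum-cost flow and merge each $v'$ back into $v$. In the result, every $v\in U_i\setminus R_i$ is adjacent to an earlier vertex of $U_i$.
\end{proof}

To pay for turning $x$ into such a flow, we use the dual LP. For potentials $\pi\in\mathbb R^V$, define
\[
\hc_{uv}=c_{uv}+\pi_u-\pi_v .
\]
These costs satisfy the triangle inequality. If $z$ and $z'$ are equivalent, then $\hc(z)-\hc(z')=c(z)-c(z')$. The next lemma is known~\cite{KTV,TV22,TV25}; a proof is included in Section~\ref{sec:tight}.

\begin{lemma}\label{lem:dual}
In polynomial time one can find potentials $\pi$, a laminar family $\cL$ of nonempty subsets of $V\setminus\{s,t\}$, and weights $w_L>0$ for $L\in\cL$, such that:
\begin{enumerate}
\item[(a)] for each $L\in\cL$, $x(\partial^-(L))=1$ and $G[L]$ is strongly connected;
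\item[(b)] for each $a\in E$, $\hc_a=\sum_{L\in\cL:\,a\in\partial^-(L)}w_L$.
\end{enumerate}
\end{lemma}

Let $w[U]$ be the total weight of the members of $\cL$ contained in $U$. Put $W=w[V]$ and $\Delta=\pi_s-\pi_t$. Every unit $s$-$t$ flow $z$ has $\hc(z)=c(z)+\Delta$. In particular,
\begin{equation}\label{eq:W}
W=\hc(x)=\LP+\Delta .
\end{equation}
A \emph{region} is a member of $\cL$ or the vertex set of a strong component of $G$. Here is our main technical lemma, which is proved in Section~\ref{sec:connect}.

\begin{lemma}\label{lem:main}
Let $L$ be a region and let $\emptyset\ne R\subseteq L$. In polynomial time one can find a vector $z$ on the arcs with both ends in $L$ such that:
\begin{enumerate}
\item[(a)] $z$ is equivalent to $2x^L$;
\item[(b)] $R$ spans $L$ in $z$;
\item[(c)] $\hc(z)\le 2\hc(x^L)+4\,w[L\setminus R]$.
\end{enumerate}
\end{lemma}

The bound for tours follows at once.

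\begin{proof}[Proof of Theorem~\ref{thm:tour}]
When $s=t$, the graph $G$ is strongly connected and $W=\LP$. Lemma~\ref{lem:main} with $L=V$ and $R=\{s\}$ gives a circulation $z$ in which $s$ spans $V$, with $c(z)=\hc(z)\le6\,\LP$. Now apply Lemma~\ref{lem:round} with $k=1$.
\end{proof}

\subsection{The Structure of Tight Cuts}\label{sec:tight}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
The dual of~\eqref{eq:lp}, restricted to the arcs of $E$, maximizes $\pi_t-\pi_s+\sum_Uw_U$ subject to $w\ge0$ and $\sum_{U:\,a\in\partial^-(U)}w_U\le\hc_a$ for $a\in E$. Compute an optimal solution and fix its potentials $\pi$. What remains is the dual of the minimum-cost arborescence LP with costs $\hc$, where $s$ and $t$ are merged into the root. Edmonds' algorithm finds an optimal solution $w$ of that dual with laminar support $\cL$~\cite[Chapter~52]{Schrijver}. Complementary slackness gives (b) and $x(\partial^-(L))=1$ for $L\in\cL$.

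Suppose that some $G[L]$ is not strongly connected, and choose $L\in\cL$ minimal with this property. Let $L'$ be a source component of $G[L]$. Every arc of $E$ entering $L'$ also enters $L$, and $x(\partial^-(L'))\ge1$. So the same arcs of $E$ enter both sets, and we may move the weight of $L$ to $L'$. The members strictly inside $L$ are strongly connected, so the family stays laminar. Repeat until (a) holds.
\end{proof}

A path in $G$ is \emph{nice} if it meets each member of $\cL$ in at most one contiguous segment. A set $S$ is \emph{compatible} if $G[S]$ is strongly connected and each member of $\cL$ that meets $S$ is a subset or a superset of $S$. Regions are compatible. For a walk $Q$, let $\cov_S(Q)$ be the total weight of the members of $\cL$ that lie inside $S$ and meet $Q$. We write $\cov$ for $\cov_V$.

\begin{lemma}[cf.~\cite{TV22}]\label{lem:nice}
If $S$ is compatible and $u,v\in S$, one can find a nice $u$-$v$ path $P^S_{uv}$ in $G[S]$. It satisfies $\hc_{uv}\le\hc(P^S_{uv})\le\cov_S(P^S_{uv})$.
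\end{lemma}

\begin{proof}
Start with any $u$-$v$ path in $G[S]$. Go through the members $M\subseteq S$ of $\cL$ from largest to smallest. If the path meets $M$, replace its portion between the first and last visit to $M$ by a path in $G[M]$. By laminarity, this does not split the segment in any set treated earlier. The final path enters only members inside $S$, each at most once. The inequalities follow from the triangle inequality and Lemma~\ref{lem:dual}(b).
\end{proof}

Fix these paths. For compatible $S$, let $P_S$ be a path $P^S_{uv}$ that maximizes $\cov_S$, and put $D_S=\cov_S(P_S)$. Then
\begin{equation}\label{eq:diam}
\hc(P_S)\le D_S\qquad\text{and}\qquad \hc_{uv}\le D_S\quad\text{for all }u,v\in S .
\end{equation}

We next describe how flow passes through a region $L$. For $v\in L$, put
\[
\mu_L(v)=x(\partial(V\setminus L;v))+\mathbf 1[v=s],\qquad
\nu_L(v)=x(\partial(v;V\setminus L))+\mathbf 1[v=t].
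\]

\begin{claim}\label{cl:region}
For every region $L$, both $\mu_L$ and $\nu_L$ are probability distributions, and
\begin{equation}\label{eq:through}
\mu_L(U)+x^L(\partial^-(U))=\nu_L(U)+x^L(\partial^+(U))\ge1\qquad\text{for all }\emptyset\ne U\subseteq L .
\end{equation}
If $C_1,\dots,C_k$ are the strong components of $G$ in topological order, then $s\in C_1$, $t\in C_k$, and every arc of $E$ between two components goes from some $C_i$ to $C_{i+1}$.
\end{claim}

\begin{proof}
The two sides of the equation are $x(\partial^-(U))+\mathbf 1[s\in U]$ and $x(\partial^+(U))+\mathbf 1[t\in U]$. They agree by flow conservation. Their value is at least $1$, trivially if $U$ contains a terminal and by~\eqref{eq:lp} otherwise.

No arc of $E$ enters $C_1$ or leaves $C_k$, so $s\in C_1$ and $t\in C_k$. For $i<k$, no flow enters $C_1\cup\dots\cup C_i$, so exactly one unit leaves it. The component $C_{i+1}$ receives at least one unit, and all of it comes from this union. Hence it receives exactly this unit. This proves the statement about arcs and shows that $\mu_{C}(C)=1$ for each component $C$. For $L\in\cL$ we have $\mu_L(L)=1$ by Lemma~\ref{lem:dual}(a). Taking $U=L$ in~\eqref{eq:through} gives $\nu_L(L)=1$.
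\end{proof}

\begin{claim}\label{cl:split}
Let $L$ be a region and let $\emptyset\ne K\subseteq L$. One can write $x^L=f+g$ with $f,g\ge0$ so that, for every $U\subseteq L\setminus K$,
\[
f(\partial^+(U))=f(\partial^-(U))+\mu_L(U),\qquad
g(\partial^-(U))=g(\partial^+(U))+\nu_L(U).
\]
\end{claim}

\begin{proof}
Let $U\subseteq L\setminus K$. Applying~\eqref{eq:through} to $L\setminus U$ gives $x^L(\partial^+(U))\ge1-\mu_L(L\setminus U)=\mu_L(U)$. By the max-flow min-cut theorem, some flow $f\le x^L$ sends $\mu_L(v)$ units from each $v\in L\setminus K$ to $K$. This is the first identity. Subtracting it from the equation in~\eqref{eq:through} gives the second for $g=x^L-f$.
\end{proof}

The last structural fact controls $\Delta$.

\begin{lemma}[\cite{KTV}]\label{lem:two}
If $s\ne t$, the data in Lemma~\ref{lem:dual} can be chosen so that $G$ has nice $s$-$t$ paths $P^1,P^2$ with no member of $\cL$ meeting both. These can be found in polynomial time. Moreover, $T=\cov(P^1)+\cov(P^2)$ satisfies $T\ge2\Delta$, and $\Delta\le\LP$.
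\end{lemma}

\begin{proof}
Suppose that $L\in\cL$ meets every $s$-$t$ path of $G$. Let $X$ be the set of vertices reachable from $s$ in $G-L$. Every arc of $E$ leaving $X$ enters $L$, while
\[
x(\partial^+(X))=1+x(\partial^-(X))\qquad\text{and}\qquad x(\partial^-(L))=1.
\]
So no arc of $E$ enters $X$, and the arcs of $E$ leaving $X$ are exactly those entering $L$. We may therefore delete $L$ from $\cL$ and decrease $\pi$ by $w_L$ on $X$. This preserves Lemma~\ref{lem:dual}.

When no such $L$ remains, contract the maximal members of $\cL$. Give them capacity $1$, and give all other vertices and all arcs infinite capacity. By Menger's theorem there are two $s$-$t$ paths that share no contracted set. Expand them using Lemma~\ref{lem:nice}. Each resulting path has $\cov(P^i)=\hc(P^i)=c(P^i)+\Delta\ge\Delta$. Thus $2\Delta\le T\le W=\LP+\Delta$.
\end{proof}

\section{Obtaining an $s$-$t$ Path}\label{sec:path}

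Let $s\ne t$, and choose the data as in Lemma~\ref{lem:two}. In this section $C$ ranges over the strong components of $G$. Every member of $\cL$ lies inside one of them. Let $x^0=x-\sum_Cx^C$ be the flow on the arcs between components.

We will apply Lemma~\ref{lem:main} in each component. This doubles the flow there, so we have to add a vector that restores the correct balance. Any walk contained in that vector can serve as the set $R$, which reduces the cost.

\begin{lemma}\label{lem:complete}
Suppose we are given a walk $Q_C$ in $G[C]$ for each $C$, and a vector $\xi$ such that:
\begin{enumerate}
\item[(i)] $\xi+2\sum_Cx^C$ is a unit $s$-$t$ flow;
\item[(ii)] $\xi\ge Q_C$ for each $C$;
\item[(iii)] every arc in the support of $\xi$ that joins two components belongs to $E$.
\end{enumerate}
Then in polynomial time one can find a Hamiltonian $s$-$t$ path of cost at most $6\,\LP+5\Delta+\Gamma$, where
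\[
\Gamma=\hc(\xi)-\hc(x^0)-4\sum_C\cov(Q_C).
\]
\end{lemma}

\begin{proof}
Let $z_C$ be given by Lemma~\ref{lem:main} for $L=C$ and $R=V(Q_C)$. Then $z=\xi+\sum_Cz_C$ is a unit $s$-$t$ flow. Since $\sum_C\hc(x^C)=W-\hc(x^0)$ and $\hc(x^0)\ge0$,
\[
c(z)=\hc(z)-\Delta\le\hc(\xi)+2W-\hc(x^0)+4\Big(W-\sum_C\cov(Q_C)\Big)-\Delta=6\,\LP+5\Delta+\Gamma .
\]
By (ii), the first vertex of $Q_C$ spans $V(Q_C)$ in $z^C$, and hence spans $C$. Lemma~\ref{lem:round} gives an integral unit $s$-$t$ flow $\bar z$ in which each $C$ lies within one weak component. The support of $\bar z$ contains an $s$-$t$ path. By (iii) and Claim~\ref{cl:region}, this path visits every $C$. So $\bar z$ is weakly connected.
\end{proof}

\subsection{Three Initial Walks}

Let $\rho_C$ be the vector with value $\nu_C(q)\mu_C(p)$ on each arc $qp$ with $q,p\in C$. It carries one unit from the exits of $C$ back to its entries, so $x^C+\rho_C$ is a circulation. Put
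\[
r=\sum_C\sum_{q,p\in C}\nu_C(q)\mu_C(p)\,\hc(P^C_{qp}),\qquad D=\sum_CD_C .
\]
By Lemma~\ref{lem:nice}, $\sum_C\hc(\rho_C)\le r$.

\begin{lemma}\label{lem:three}
In polynomial time one can find three inputs to Lemma~\ref{lem:complete} whose values of $\Gamma$ satisfy
\[
\Gamma_1\le2r+D-3T,\qquad \Gamma_2\le r-2D,\qquad \Gamma_3\le2\,\LP-3r .
\]
\end{lemma}

\begin{proof}
\emph{First walk.} Each of $P^1,P^2$ meets every component in one nonempty segment. For odd $i$, let $Q_{C_i}$ follow the segment of $P^1$, take the fixed nice path to the start of the segment of $P^2$, and follow that segment. For even $i$, exchange the roles of $P^1$ and $P^2$. Each walk ends on the path on which the next one starts. So arcs of $P^1$ and $P^2$ join these walks into one $s$-$t$ walk $Q$. We have $\hc(Q)\le T+D$ and $\sum_C\cov(Q_C)\ge T$. Take $\xi=Q+2\sum_C\rho_C$. Then $\Gamma_1\le T+D+2r-4T$.

\emph{Second walk.} Let $Q_C$ be the closed walk formed by $P_C$ and the fixed nice path back to its start. Then $\hc(Q_C)\le2D_C$ and $\cov(Q_C)\ge D_C$. Take $\xi=x^0+\sum_C(\rho_C+Q_C)$. Then $\Gamma_2\le r+2D-4D$.

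\emph{Third walk.} For each $C$, pick $q,p\in C$ and let $Q_C=P^C_{qp}$. Let $\xi$ consist of $x^0$ and, for each $C$, the path $Q_C$, the value $\nu_C(v)$ on each arc $vq$, and the value $\mu_C(v)$ on each arc $pv$. The part added in $C$ is equivalent to $\rho_C$, so (i) holds. By Lemma~\ref{lem:nice}, $C$ contributes at most
\begin{equation}\label{eq:third}
\hc(\nu_C,q)+\hc(p,\mu_C)-3\hc(P^C_{qp})
\end{equation}
to $\Gamma_3$. Choose $q$ and $p$ to minimize~\eqref{eq:third}. The minimum is at most the expectation for independent $q\sim\nu_C$ and $p\sim\mu_C$. The potentials cancel in the expectations of the first two terms, which equal $c(\nu_C,\nu_C)$ and $c(\mu_C,\mu_C)$.

For $a\in C$, Claim~\ref{cl:split} with $K=\{a\}$ splits $x^C$ into a flow from $\mu_C$ to $a$ and a flow from $a$ to $\nu_C$. Decomposing these flows into paths and cycles gives $c(\mu_C,a)+c(a,\nu_C)\le c(x^C)$. Averaging over $a\sim\mu_C$ shows $c(\mu_C,\mu_C)\le c(x^C)$. Averaging over $a\sim\nu_C$ shows $c(\nu_C,\nu_C)\le c(x^C)$. Summing over $C$ yields $\Gamma_3\le2\,\LP-3r$.
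\end{proof}

\subsection{Choosing the Best Walk}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
By Lemma~\ref{lem:three} and $T\ge2\Delta$,
\[
\min_i\Gamma_i\le\frac{6\Gamma_1+3\Gamma_2+5\Gamma_3}{14}\le\frac{10\,\LP-18T}{14}\le\frac{5\,\LP-18\Delta}{7}.
\]
So Lemma~\ref{lem:complete} gives a Hamiltonian $s$-$t$ path of cost at most $(47\,\LP+17\Delta)/7$. Since $\Delta\le\LP$, this is at most $\frac{64}{7}\LP$.
\end{proof}

\section{Guaranteeing Connectivity}\label{sec:connect}

It remains to prove Lemma~\ref{lem:main}. We first describe a rerouting procedure on nested strong components. It does not refer to $\cL$, and it works for any potentials $\pi$.

\subsection{Sweeping the Strong Components}

\begin{definition}\label{def:dec}
A \emph{decomposition} of $Y\subseteq V$ is a forest $\cS$ of vertex sets built as follows. Its roots are the strong components of $G[Y]$. Each $S\in\cS$ comes with a nonempty \emph{body} $B_S\subseteq S$, a path $P_S$ in $G[B_S]$, and a number $D_S$ satisfying~\eqref{eq:diam}. The children of $S$ are the strong components of $G[S\setminus B_S]$.
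\end{definition}

The bodies partition $Y$. Reversing all arcs, each keeping its cost, preserves both this definition and the definition of spanning. So the next lemma also holds with $\partial^+$ and $\partial^-$ exchanged.

\begin{lemma}\label{lem:sweep}
Let $Y\subseteq L\subseteq V$, let $\cS$ be a decomposition of $Y$, and let $h$ be a vector on the arcs of $G[L]$. Let $\cH$ consist of the maximal sets $S\in\cS$ with $h(\partial^-(S))<1$. Assume that $h(\partial^+(H))\le h(\partial^-(H))$ for all $H\in\cH$. In polynomial time one can find a vector $z$ equivalent to $h$, on the arcs with both ends in $L$, and an order $S_1,\dots,S_m$ of the sets of $\cS$ that lie in no set of $\cH$, such that:
\begin{enumerate}
\item[(a)] for each $j$, the set $(L\setminus Y)\cup B_{S_1}\cup\dots\cup B_{S_{j-1}}$ spans $V(P_{S_j})$ in $z$;
\item[(b)] $\hc(z)\le\hc(h)+3\sum_{j=1}^mD_{S_j}+2\sum_{H\in\cH}D_H$.
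\end{enumerate}
\end{lemma}

\begin{proof}
Visit $\cS$ in preorder, skipping the proper descendants of sets in $\cH$. Take the roots, and the children of each set, in topological order. Let $S_1,\dots,S_m$ be the visited sets outside $\cH$, in this order.

Start with $z=h$. At any time, let $X$ be the union of $L\setminus Y$ and the bodies of the sets $S_j$ visited so far. Let $X'$ be the union of $X$ and the visited sets of $\cH$. We maintain two invariants, which hold initially:
\begin{enumerate}
\item[(I1)] $z(\partial(X;v))=h(\partial(X';v))$ for every $v\in L\setminus X'$;
\item[(I2)] $z$ agrees with $h$ on the arcs with both ends in $L\setminus X'$.
\end{enumerate}

Let $S$ be the next set to be visited. It is disjoint from $X'$. Consider an arc of $G[L]$ that enters $S$. By the topological order, its tail lies in $L\setminus Y$, in the body of an ancestor of $S$, or in an earlier sibling of $S$ or of one of its ancestors. (Roots count as siblings.) In every case the tail is in $X'$. So (I1) gives
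\begin{equation}\label{eq:supply}
z(\partial(X;S))=h(\partial^-(S)).
\end{equation}

\emph{Case 1: $S\notin\cH$.} The value in~\eqref{eq:supply} is at least $1$. Choose $\theta\le z$ supported on $\partial(X;S)$ with total value $1$. Let $P_S$ run from $a$ to $b$. For each arc $uv$, remove $\theta_{uv}$ from $uv$ and add the same amount to both $ua$ and $bv$. Then add one copy of $P_S$. The new vector is equivalent to the old one. We have $\hc_{ua}\le\hc_{uv}+D_S$, $\hc_{bv}\le D_S$ and $\hc(P_S)\le D_S$. So the cost rises by at most $3D_S$.

Now $a$ receives a unit from $X$, and every arc of $P_S$ carries a unit. Hence $X$ spans $V(P_S)$. The body $B_S$ joins $X$ and $X'$. Any flow removed from an arc $uv$ has been replaced on $bv$, and $b\in B_S$. By (I2), the arcs from $B_S$ to vertices outside the new $X'$ carried $h$ before this step. So (I1) is preserved. All changed arcs have their tails in the new $X'$, so (I2) is preserved too.

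\emph{Case 2: $S\in\cH$.} By (I2), the arcs from $S$ to $L\setminus(X'\cup S)$ still carry $h$. Their total value is at most $h(\partial^+(S))\le h(\partial^-(S))$, which is less than $1$. By~\eqref{eq:supply}, we can pair all of this flow with an equal amount of flow on $\partial(X;S)$. Suppose an amount on an entering arc $uv$ is paired with the same amount on a leaving arc $v'u'$. Remove it from these two arcs and add it to $uu'$ and to $v'v$. The new vector is equivalent to the old one. We have
\[
\hc_{uu'}\le\hc_{uv}+D_S+\hc_{v'u'}\qquad\text{and}\qquad\hc_{v'v}\le D_S,
\]
so the cost rises by at most $2D_S$.

The set $S$ joins $X'$ but not $X$. Each vertex $u'$ outside the new $X'$ gains exactly $h(\partial(S;u'))$ units from $X$, so (I1) is preserved. Again all changed arcs have their tails in the new $X'$, so (I2) is preserved.

Summing the increases proves (b). The arcs that witness spanning in Case~1 have both ends in $X$ after that step. Later steps remove flow only from arcs with an end outside $X$. This proves (a).
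\end{proof}

\subsection{Spanning a Region}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We use induction on $|L|$. Write $\mu=\mu_L$ and $\nu=\nu_L$.

\medskip\noindent\emph{The decomposition.}
Let $K$ be the union of $R$ and all members $M\subsetneq L$ of $\cL$ that meet $R$. Put $Y=L\setminus K$. By laminarity, a member of $\cL$ that meets $Y$ either lies in $Y$ or contains $L$. Members of $\cL$ are strongly connected, so each strong component $S$ of $G[Y]$ is compatible. Take $P_S$ and $D_S=\cov_S(P_S)$ as in Section~\ref{sec:tight}. Let $B_S$ be the union of $V(P_S)$ and all members $M\subseteq S$ of $\cL$ that meet $P_S$.

By laminarity again, a member of $\cL$ inside $S$ either lies in $B_S$ or avoids it. So the strong components of $G[S\setminus B_S]$ are compatible, and we can continue in the same way. The result is a decomposition $\cS$ of $Y$.

\medskip\noindent\emph{The smaller regions.}
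Let $\cM$ consist of the maximal sets among the members of $\cL$ that were used to form $K$ or a body. They are disjoint proper subsets of $L$. For $M\in\cM$, put $R_M=R\cap M$ if $M\subseteq K$, and $R_M=V(P_S)\cap M$ if $M\subseteq B_S$. This set is nonempty. Let $z_M$ be given by induction for $M$ and $R_M$. In the vector $\sum_Mz_M$,
\begin{equation}\label{eq:inner}
R\text{ spans }K,\qquad\text{and}\qquad V(P_S)\text{ spans }B_S\text{ for every }S\in\cS .
\end{equation}
The members of $\cL$ counted in $D_S$ lie in $B_S$ and meet $P_S$. Those counted in $w[M\setminus R_M]$ lie in $M$ and avoid $R_M$. So no member is counted twice, and all of them avoid $R$. Thus
\begin{equation}\label{eq:count}
\sum_{S\in\cS}D_S+\sum_{M\in\cM}w[M\setminus R_M]\le w[L\setminus R].
\end{equation}
We still have the flow $x'=x^L-\sum_Mx^M$ at our disposal. Each $M\in\cM$ lies in $K$ or in a single body. So no arc inside such a set enters or leaves a set of $\cS$.

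\medskip\noindent\emph{Choosing a direction.}
Split $x^L=f+g$ by Claim~\ref{cl:split}, using the set $K$. For $S\in\cS$, put
\begin{equation}\label{eq:ab}
\begin{aligned}
\alpha(S)&=f(\partial^+(S))=f(\partial^-(S))+\mu(S),\\
\beta(S)&=g(\partial^-(S))=g(\partial^+(S))+\nu(S).
\end{aligned}
\end{equation}
By~\eqref{eq:through}, $\alpha(S)+\beta(S)\ge1$. Let $\cH$ consist of the maximal sets in $\cS$ with $\beta<1/2$, and let $\cH'$ consist of the maximal sets in $\cS$ with $\alpha<1/2$. No set belongs to both families. So one of them accounts for at most half of $\sum_SD_S$.

Reversing all arcs and exchanging $(f,\mu,\alpha)$ with $(g,\nu,\beta)$ preserves~\eqref{eq:through} and~\eqref{eq:ab}, and exchanges $\cH$ with $\cH'$. The argument below is valid in either orientation. We may therefore assume that
\begin{equation}\label{eq:half}
2\sum_{H\in\cH}D_H\le\sum_{S\in\cS}D_S .
\end{equation}

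\medskip\noindent\emph{The first sweep.}
Let $h_1$ be zero on the arcs inside a set of $\cM\cup\cH$, and equal to $2g$ on all other arcs. If $S\in\cS$ is not a proper subset of a set in $\cH$, then $h_1=2g$ on all arcs that enter or leave $S$. So $\cH$ is exactly the family of maximal sets with $h_1(\partial^-(S))<1$. By~\eqref{eq:ab}, $h_1(\partial^+(H))\le h_1(\partial^-(H))$ for $H\in\cH$. Apply Lemma~\ref{lem:sweep} to $\cS$ and $h_1$, and let $z_1$ be the result.

\medskip\noindent\emph{The second sweep.}
Let $h_2=2x'-h_1$, which is nonnegative. Let $Y'$ be the union of the sets in $\cH$. These sets are strongly connected, and arcs of $G$ between them go forward in the preorder used in Lemma~\ref{lem:sweep}. So they are the strong components of $G[Y']$. Together with their descendants they form a decomposition $\cS'$ of $Y'$.

Let $S\in\cS'$ be contained in $H\in\cH$. Since $h_1$ vanishes inside $H$, we get from~\eqref{eq:through} and~\eqref{eq:ab} that
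\begin{align*}
h_2(\partial^+(S))&=2x^L(\partial^+(S))-2g(\partial(S;L\setminus H))\\
&\ge2-2\nu(H)-2g(\partial^+(H))\;=\;2-2\beta(H)\;>\;1 .
\end{align*}
Apply the reversed form of Lemma~\ref{lem:sweep} to $\cS'$ and $h_2$. Its exceptional family is empty, so every set of $\cS'$ appears in its order. Let $z_2$ be the result.

\medskip\noindent\emph{Putting the parts together.}
Let $z=z_1+z_2+\sum_Mz_M$. It is equivalent to $h_1+h_2+2\sum_Mx^M=2x^L$, which proves (a).

By~\eqref{eq:inner}, $R$ spans $K=L\setminus Y$. Go through the sets $S$ in the order of the first sweep. Lemma~\ref{lem:sweep}(a) shows that $R$ spans $V(P_S)$, and then~\eqref{eq:inner} shows that it spans $B_S$. Hence $R$ spans $L\setminus Y'$. The same argument, in the order of the second sweep, shows that $R$ spans $L$. This proves (b).

Each $S\in\cS$ appears in exactly one of the two orders. By Lemma~\ref{lem:sweep}(b) and induction,
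\[
\hc(z)\le2\hc(x^L)+3\sum_{S\in\cS}D_S+2\sum_{H\in\cH}D_H+4\sum_{M\in\cM}w[M\setminus R_M].
\]
Now~\eqref{eq:half} and~\eqref{eq:count} give (c).

Finally, each member of $\cL$ causes at most one recursive call. All flow values can be kept as integer multiples of $1/N$, where $N$ is a common denominator of $x$. So the construction takes polynomial time.
\end{proof}

\section{Improved Bounds for Node-Weighted Instances}\label{sec:node}

An instance is \emph{node-weighted} if $c$ is the shortest-path metric of a strongly connected digraph in which each arc $uv$ has length $\omega_u+\omega_v$, for some $\omega\in\mathbb R^V_{\ge0}$. Unweighted digraphs are the case $\omega\equiv1/2$. Here one sweep suffices, and no doubling is needed.

\begin{theorem}\label{thm:node}
On node-weighted instances of ATSPP or ATSP, a solution of cost at most $4\,\LP$ can be found in polynomial time.
\end{theorem}

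\begin{proof}
Reroute the flow on each arc along a shortest path of the underlying digraph. This keeps $x$ feasible and optimal, so we may assume that $c_{uv}=\omega_u+\omega_v$ on $E$. With $\pi=-\omega$, we have $\hc_{uv}=2\omega_v$ on $E$. Put $Y=V\setminus\{s,t\}$. At least one unit enters and leaves each vertex of $Y$, so $\LP\ge2\omega(Y)$.

Decompose $Y$ as follows. In each strong component $S$ that arises, fix a path in $G[S]$ for every ordered pair of vertices. Let $P_S$ be one of these paths with the largest total vertex weight. Put $B_S=V(P_S)$ and $D_S=2\omega(B_S)$. Then~\eqref{eq:diam} holds, and $\sum_SD_S=2\omega(Y)\le\LP$.

Apply Lemma~\ref{lem:sweep} with $L=V$ and $h=x$. The family $\cH$ is empty by~\eqref{eq:lp}. We obtain a unit $s$-$t$ flow $z$ in which $\{s,t\}$ spans $V$, with $c(z)\le c(x)+3\sum_SD_S\le4\,\LP$. Lemma~\ref{lem:round} gives an integral unit $s$-$t$ flow in which every vertex is weakly connected to $s$ or $t$. This flow also connects $s$ to $t$, so it is weakly connected.
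\end{proof}

\section{Conclusion}

We have shown that the integrality gap lies between $2$ and $64/7$ for ATSPP, and between $2$ and $6$ for ATSP. The main question is whether both gaps equal $2$. The criterion of Lemma~\ref{lem:round} loses nothing in principle, since $s$ spans $V$ in every Hamiltonian path or cycle. All of our loss comes from constructing the fractional flow.

It also remains open whether the two gaps are equal~\cite[Open Problem~9.25]{TV25}. Our bounds differ because the total dual weight $W$ can exceed the LP value for paths. A natural next step is to prove the bound of $6$ for ATSPP as well.

\end{document}
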